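# Colonized gaps: exact large-gap asymptotics in the bulk and at the edges for every β > 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\beta>0$ we find the asymptotics, including the multiplicative constant, of the probability that a large interval contains exactly $n$ points of the $\mathrm{Sine}_\beta$, $\mathrm{Airy}_\beta$ or hard-edge process. The case $n=0$ proves the conjecture of Borot, Eynard, Majumdar and Nadal on the left tail of the Tracy–Widom $\beta$ law. It also evaluates the constants left undetermined by Valkó–Virág and by Ramírez–Rider–Zeitouni. The estimates are uniform in $n$ and confirm predictions of Dyson, Fogler–Shklovskii and Forrester–Witte. Following Bertola and Lee, we treat the points in the gap as a finite matrix model living at a spectral outpost.

## 1. Introduction

Throughout, $\Delta(x)=\prod_{i<j}(x_i-x_j)$ and
$$b=\beta/2,\qquad g=\frac1b-1,\qquad \chi=b+\frac1b-3=bg^2-1 .$$

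We study three point processes, each obtained as $N\to\infty$ from an $N$-particle ensemble.

* **Bulk.** Let the angles $\varphi_j\in(-\pi,\pi]$ have density proportional to $|\Delta(e^{i\varphi})|^{2b}$. The points $N\varphi_j/2\pi$ converge to the unit-intensity $\mathrm{Sine}_\beta$ process [KS, N]. Let $P_n^{\rm bulk}$ be the probability of exactly $n$ points in $(-L/2,L/2)$, and put $S=\pi L$.

* **Soft edge.** Let $x_j>0$ have density proportional to $|\Delta(x)|^{2b}\prod e^{-bx_j}$. The largest of the points $(x_j-4N)/(2^{4/3}N^{1/3})$ converge jointly to the $\mathrm{Airy}_\beta$ points $\zeta_1>\zeta_2>\cdots$, and $\zeta_1$ has the law $\mathrm{TW}_\beta$ [RRV, Theorem 1.4]. Let $P_n^{\rm soft}$ be the probability of exactly $n$ points in $(-t,\infty)$, and put $S=\sqrt2\,t^{3/2}$.

* **Hard edge.** Let $x_j\in(0,1)$ have density proportional to $|\Delta(x)|^{2b}\prod x_j^{b\alpha}$, where $b\alpha>-1$. The points $4N^2x_j$ converge to the hard-edge process of [RR], normalized to have asymptotic density $1/(2\pi\sqrt x)$; see [LV]. Let $P_n^{\rm hard}$ be the probability of exactly $n$ points in $(0,s)$, and put $S=\sqrt s$.

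### 1.1 Previous results

*Bulk.* Dyson [D62] predicted the first two terms of $\log P_0^{\rm bulk}$ in 1962. Valkó and Virág [VV] proved the asymptotics for all $\beta$ up to an undetermined constant factor $\kappa_\beta$. The constant was known for $\beta=1,2,4$ [Kr, E, DIKZ]. Forrester [F14] conjectured its general value.

*Soft edge.* For general $\beta$, only the leading term $\log P_0^{\rm soft}\sim-\beta t^3/24$ was known [RRV]. Leading-order results at finite $N$ are in [BBBK, WZ]. The full asymptotics were conjectured in [BEMN]. They were known for $\beta=1,2,4$ [DIK, BBD], with partial results for $\beta=6$ [GIKM, IP]. The expansions of [BG] apply when the wall is at a macroscopic distance from the edge, and do not reach the Tracy–Widom scale.

*Hard edge.* Ramírez, Rider and Zeitouni [RRZ] found $P_0^{\rm hard}$ up to a constant factor. The constant was known for $b\alpha\in\mathbb Z_{\ge0}$ [F12] and in classical cases such as $\beta=2$ [DKV].

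*Points in the gap.* For $n\ge1$, precise results were available for $\beta=1,2,4$; see [BTW, F14]. For general $\beta$ there were large deviation principles at speed $S^2$ [HV, H], which do not distinguish $n=o(S)$ from $n=0$. The dependence on $S$ for $n\ll S$ was predicted by Dyson [D95], Fogler–Shklovskii [FS] and Forrester–Witte [FW].

### 1.2 Results

Let
$$\Lambda(x)=\frac{\partial}{\partial z}\Big|_{z=0}\sum_{j,k\ge0}(x+j+kb)^{-z},$$
where the sum is the analytically continued Barnes double zeta function. Put
$$\omega=b^{\chi/12}e^{\Lambda(1)},\qquad H_n=\prod_{j=1}^n\frac{\Gamma(jb)}{\sqrt{2\pi}} .$$

**Theorem 1.** *Fix $\beta>0$ and, at the hard edge, $\alpha>-1/b$. There is $c_0>0$ such that, uniformly over integers $n\ge0$ with $n+1\le c_0S$, the following hold up to a factor $\exp O\big((n+1)^3/S\big)$:*

$$P_n^{\rm bulk}\simeq 2^{-\frac{4\chi}3-1}\omega^3\,S^{\chi/4}\,H_n\,(4bS)^{-bn(n-g)/2}\exp\Big(-\frac{bS^2}{8}+\frac{b(2n-g)S}{2}\Big),\tag{1.1}$$

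$$P_n^{\rm soft}\simeq 2^{-\frac{13\chi}{12}-1}\omega\,S^{\chi/12}\,H_n\,(8bS)^{-bn(n-g)/2}\exp\Big(-\frac{bS^2}{24}+\frac{b(2n-g)S}{3}\Big),\tag{1.2}$$

$$P_n^{\rm hard}\simeq 2^{b\alpha g}e^{\Lambda(1)-\Lambda(1+b\alpha+bn)}(bS)^{-b\alpha(\alpha+g)/2}H_n\,(4bS)^{-bn(n+\alpha)}\exp\Big(-\frac{bS^2}{4}+b(2n+\alpha)S\Big).\tag{1.3}$$

In particular, for every $\beta>0$,
$$\mathbb P(\mathrm{TW}_\beta\le -t)=2^{-\frac{25\chi}{24}-1}\,\omega\; t^{\chi/8}\exp\Big(-\frac{\beta t^3}{24}+\frac{\sqrt2}{3}\Big(\frac\beta2-1\Big)t^{3/2}+O(t^{-3/2})\Big),$$
and the Valkó–Virág constant is $\kappa_\beta=2^{-19\chi/12-1}\omega^3$. In the notation of [F14], $\omega=\sqrt{2\pi}/\rho_2(1,2/\beta)$, so these are the conjectured formulas. For $\beta=2$ we have $\chi=-1$ and $\omega=e^{\zeta'(-1)}$, which gives the known constants.

The dependence on $S$ in Theorem 1 is the one predicted in [D95, FS, FW]. The formulas are asymptotic equivalences when $n=o(S^{1/3})$. In the whole range $n=o(S)$, the error in the logarithm is $o((n+1)^2)$.

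**Theorem 2.** *Fix $n\ge1$, condition on exactly $n$ points in the interval, and let $S\to\infty$. The rescaled points $\sqrt{2\pi/L}\,x$ in the bulk, and $(2/t)^{1/4}(\zeta+t/2)$ at the soft edge, converge in law to the ensemble with density proportional to $|\Delta(x)|^\beta\prod e^{-bx_i^2}$. At the hard edge, the points $x/\sqrt s$ converge to the ensemble with density proportional to $|\Delta(x)|^\beta\prod x_i^{b\alpha}e^{-bx_i}$.*

### 1.3 Method

Bertola and Lee [BL] studied the first eigenvalues to appear at an *outpost*, an isolated critical point of the effective potential outside the spectrum. Their idea is that this colony looks from outside like a single point charge, and from inside, in a suitable conformal coordinate, like a finite matrix model.

A large gap contains such an outpost, namely the bottom of the effective potential. We fuse the $n$ points into one charge there and treat the outer gas (§§2–4) and the colony (§5) separately. Riemann–Hilbert analysis is unavailable for general $\beta$. Instead we send the outpost to infinity by a Möbius map, which turns the loop equations of the outer gas into polynomial identities. Four of them, together with one identity attached to the random position of the outpost, give rigidity uniformly in $N$. This uniformity lets us deform a microscopic gap all the way to a Selberg integral.

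Deformation to a Selberg integral was used for $\beta=2$ in [DIKZ, DIK]. Loop equations for $\beta$-ensembles go back to [J], and they were used for high-moment bounds in [BMP]. For transport methods see [BFG].

Constants $c,C>0$ and implied constants depend only on $\beta$ and $\alpha$.

## 2. The outer gas

Let $\tau\in[0,1)$, and define $\lambda\in[0,1)$, $r$ and $\varsigma$ by
$$\tau=\frac{2\lambda}{1+\lambda^2},\qquad r=\sqrt{1-\tau^2},\qquad \varsigma=\frac{1-\lambda}{1+\lambda}.$$
Write $u=\cos\theta$ with $\theta\in[0,\pi]$. In each of the three cases we use a polynomial $Q(u)=q_0+2q_1\cos\theta+2q_2\cos2\theta$ and the probability measure $\rho=Q_*\,d\theta/(\pi Q)$ on $[-1,1]$.

| | $Q$ | $Q_*$ | $(q_0,q_1,q_2)$ | $(\gamma_1,\gamma_2)$ |
|---|---|---|---|---|
| bulk | $1+\tau\cos2\theta$ | $r$ | $(1,0,\tau/2)$ | $(0,2\lambda)$ |
| soft | $(1+\tau\cos\theta)^2$ | $r^3$ | $(1+\tau^2/2,\tau,\tau^2/4)$ | $(2\lambda,-2\lambda^2)$ |
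| hard | $1+\tau\cos\theta$ | $r$ | $(1,\tau/2,0)$ | $(\lambda,-\lambda^2)$ |

Here $\gamma_k=\frac k\pi\int_0^\pi\cos k\theta\,\log Q\,d\theta$. These numbers are computed from $1+\tau\cos\theta=|1+\lambda e^{i\theta}|^2/(1+\lambda^2)$, and $|\gamma_k|\le2$. Put
$$U(u)=\int\log|u-v|\,\rho(dv),\qquad \mathcal H(\tau)=-\int\log\Big(\frac\pi2\frac{d\rho}{du}\Big)d\rho .$$
On $[-1,1]$ we have $U=-\log2-2\sum_{k\ge1}k^{-1}\cos k\theta\int\cos k\theta'\,d\rho$, so $U$ is smooth there. Also $\mathcal H(0)=0$.

For $u_1,\dots,u_m\in[-1,1]$ let $\xi=\sum\delta_{u_j}-m\rho$ and $\xi_k=\int\cos k\theta\,d\xi$. Given a real number $\nu$, with $\nu\ge0$ in the soft case, define
$$\Omega=|\Delta(u)|^{2b}\exp\Big(-2bm\sum_jU(u_j)+bm^2\!\int U\,d\rho-b(\nu+g)\!\int\log Q\,d\xi\Big),\qquad \mathcal Z(\tau)=\int_{[-1,1]^m}\Omega\,du .$$
The parameter $\nu$ records the charge at the outpost $u=\infty$. In §§2–5, expectations refer to $\Omega\,du/\mathcal Z$, and
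$$S=mQ_*,\qquad K=1+|\nu|,\qquad\text{with the standing assumption } S\ge K .$$
In §6 this $S$ will converge to the $S$ of Theorem 1.

### A second coordinate in the soft case

The map $y=(u+\tau)/(1+\tau u)$ preserves $[-1,1]$ and has derivative $y'=r^2/Q=(1-\tau y)^2/r^2$. It sends $\rho$ to
$$\sigma(dy)=\frac{(1-\tau y)\,dy}{\pi\sqrt{1-y^2}},\qquad\text{for which}\quad\int\log|y-\tilde y|\,\sigma(d\tilde y)=\tau y-\log 2 .$$
Set
$$\psi=\int\log(1-\tau y)\,d\sigma=1-r+\log\frac{1+r}2 .$$
Changing variables in $\mathcal H$ gives $\int\log y'\,d\rho=-\psi-\mathcal H$. The identity $|y-\tilde y|^2=y'\tilde y'|u-\tilde u|^2$ then gives
$$|\Delta(y)|^{2b}\prod_je^{-2bm\tau y_j}(1-\tau y_j)^{2b\nu}\,dy=2^{-bm^2}e^{bm^2\tau^2/2+bm(2\nu-g)\psi-bgm\mathcal H}\;\Omega\,du.\tag{2.1}$$

### Loop equations

Let $V$ be a $C^1$ vector field on $[-1,1]^m$ such that $V_j=0$ when $u_j=\pm1$, and $V_i=V_j$ when $u_i=u_j$. Then $D_V=\operatorname{div}V+V\cdot\nabla\log\Omega$ is bounded. Integration by parts gives, for $F\in C^1$,
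$$\mathbb E[D_VF]=-\mathbb E[V\cdot\nabla F].\tag{2.2}$$

Write $h[u,v]=(h(u)-h(v))/(u-v)$. If $V_j=h(u_j)$, then
$$\frac{D_V}b=\sum_{i,j}h[u_i,u_j]-2m\sum_j(hU')(u_j)+\sum_j\Big(gh'-(\nu+g)\frac{hQ'}Q\Big)(u_j).$$
Since $U'(u)=\mathrm{p.v.}\int\rho(dv)/(u-v)$, the first two terms equal
$$\iint h[u,v]\,d\xi\,d\xi-2m\int\Big(\mathrm{p.v.}\!\int\frac{h(v)\rho(dv)}{u-v}\Big)\xi(du).$$

Let $f_k(u)=\sin\theta\sin k\theta$, which is a polynomial in $u$. For $k\ge1$ we have the following identities, in which $T_k$ is the Chebyshev polynomial:
$$f_k[u,v]=-T_k(u)-T_k(v)-2\sum_{a=1}^{k-1}T_a(u)T_{k-a}(v),$$
$$\mathrm{p.v.}\!\int_{-1}^1\frac{f_k(v)\,dv}{\pi(u-v)\sqrt{1-v^2}}=T_k(u),\qquad \frac1\pi\int_0^\pi f_k'(\cos\theta)\,d\theta=-\mathbf 1_{k\text{ even}} .$$
Also $\frac1\pi\int_0^\pi(f_kQ'/Q)\,d\theta=\gamma_k$, by integration by parts.

Take $h=Qf_k$. Write $D_k$ for the corresponding $D_V$, and $X_k=V\cdot\nabla$. The identities above give
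$$\frac{D_k}{2b}=-e_k+S\mu_k+\ell_k,\tag{2.3}$$
where
$$e_k=S\xi_k+\sum_{l=-2}^2q_{|l|}\sum_{a=1}^{k+l-1}\xi_a\xi_{k+l-a},\qquad \mu_k=-\tfrac12\big(\nu\gamma_k+g\mathbf 1_{k\text{ even}}\big),$$
and $\ell_k=\frac12\int(gQf_k'-\nu Q'f_k)\,d\xi$. We only use $k\le4$. Then $\ell_k$ is a linear combination of $\xi_1,\dots,\xi_{k+2}$ with coefficients $O(K)$.

## 3. Uniform rigidity

Let $R=|\xi_1|+\dots+|\xi_4|$.

**Proposition 3.** *For all $p\ge2$ we have $\|R\|_p\le C(K+\sqrt p)$, uniformly in $m$ and $\tau$. Consequently*
$$\mathbb E\exp\big(c\,(R-CK)_+^2\big)\le C.\tag{3.1}$$

Put
$$M_0=\sum_jQ(u_j)=S+2q_1\xi_1+2q_2\xi_2,\qquad \eta_k=\sum_jQ(u_j)T_k(u_j)=\sum_{l=-2}^2q_{|l|}\xi_{|k+l|}\quad(k\ge1).\tag{3.2}$$
Positivity of $Q$ gives $|\eta_k|\le M_0$. Let $M=S+M_0+|\xi_1|$.

**Lemma 4.** *The following hold for every configuration.*

(a) *$|\xi_k|\le CM$ for $k\le6$. In particular $M\asymp S+R$.*

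(b) *$MR\le C\mathcal E$, where $\mathcal E=|e_1|+\dots+|e_4|+q_1\xi_1^2$.*

(c) *$q_1\xi_1^2\le C|e_1|$, except possibly in the soft case with $\tau>1/10$ and $\xi_1>0$.*

*Proof.* (a) If $\tau\le1/10$, then $|\xi_k|\le2m\le 2.1\,S$. Otherwise the top coefficient of $Q$ is bounded below, and we solve (3.2) successively for $\xi_2,\xi_3,\dots$.

(b), (c) Direct substitution gives
$$e_1=\xi_1(S+q_1\xi_1+2q_2\xi_2)=\xi_1(M_0-q_1\xi_1),\tag{3.3}$$
$$e_2=\xi_2(S+q_2\xi_2)-(q_0+2q_2)\xi_1^2+2\xi_1\eta_1.\tag{3.4}$$
We first show that $M|\xi_1|\le C\mathcal E$.

If $\tau\le1/10$, then $M\le CS$ and $|e_1|\ge S|\xi_1|/2$. In the hard case with $\tau>1/10$, we have $M\le C(S+M_0)$ and $e_1=\xi_1(S+M_0)/2$. In both situations $\xi_1^2\le M|\xi_1|\le C|e_1|$, which also proves (c) there. In the remaining cases of (c), either $q_1=0$ or $\xi_1\le0$, and (c) follows from (3.3).

Now consider the bulk and soft cases with $\tau>1/10$, so that $q_2\asymp1$. Set
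$$w=S+2q_2\xi_2+2i\sqrt{q_2(q_0+2q_2)}\;\xi_1 .$$
By (3.3) and (3.4),
$$w^2-S^2=4q_2(e_2-2\xi_1\eta_1)+4i\sqrt{q_2(q_0+2q_2)}\,(e_1-q_1\xi_1^2).$$
This is $O(\mathcal E)$, because $|\xi_1\eta_1|\le|\xi_1|M_0=|e_1+q_1\xi_1^2|$. The number $w+S$ has real part $S+M_0-2q_1\xi_1$ and imaginary part comparable to $\xi_1$. Hence $|w+S|\ge cM$. Also $|w-S|\ge c|\xi_1|$. Multiplying the two bounds gives $M|\xi_1|\le C\mathcal E$.

In all cases, (3.4) reads $e_2=\xi_2(S+M_0)/2+O(M|\xi_1|)$. Together with $|\xi_1\xi_2|\le CM|\xi_1|$, this gives $M|\xi_2|\le C\mathcal E$.

For $k=3,4$, every product in $e_k$ contains a factor $\xi_a$ with $a<k$. So $S|\xi_k|\le|e_k|+CM\sum_{a<k}|\xi_a|$. Since $M\le2S+C(|\xi_1|+|\xi_2|)$, we get $M|\xi_k|\le C\mathcal E$, first for $k=3$ and then for $k=4$. ∎

For the exceptional case in (c), we use a vector field with two poles. One is at the deterministic outpost and the other is at the outpost of the actual configuration.

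**Lemma 5.** *In the soft case with $\tau>1/10$, we have $\|(\xi_1)_+^2\|_p\le p+C\sqrt p\,\|M\|_p$ for $p\ge2$.*

*Proof.* Work in the variables $y_j$, whose density is proportional to the left side of (2.1). Put
$$z_0=1/\tau,\qquad d=z_0^2-1,\qquad G(z)=\sum_j\frac1{z-y_j},\qquad\phi=G-m\tau .$$
Since $u=-z_0+d/(z_0-y)$ and $\int\sigma(dy)/(z_0-y)=\tau$, we have
$$\xi_1=d\,\phi(z_0),\qquad M_0=\tau^2d^2|G'(z_0)| .$$

The function $\phi$ is convex and decreasing on $(1,\infty)$, and $\phi(z_0+1)\le0$. So on $\{\xi_1>0\}$ it has a unique zero $z_*\in(z_0,z_0+1]$. The numbers
$$\pi_j=\frac{\partial z_*}{\partial y_j}=\frac{(z_*-y_j)^{-2}}{|G'(z_*)|}$$
are positive and sum to $1$. Define
$$k_z(y)=\frac{1-y^2}{z-y}=z+y-\frac{z^2-1}{z-y},\qquad V_j=k_{z_0}(y_j)-k_{z_*}(y_j)=\frac{(z_*-z_0)(1-y_j^2)}{(z_0-y_j)(z_*-y_j)}\in[0,2].$$
For every $z>1$,
$$\sum_{i,j}k_z[y_i,y_j]-2m\tau\sum_jk_z(y_j)=-(z^2-1)\phi(z)^2+m^2(\tau z-1)^2-m^2\tau^2-2m\tau\sum_j y_j .$$
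Subtract this identity at $z_*$ from the same identity at $z_0$. For the divergence $D_V$ taken with respect to the density of the $y_j$, we obtain
$$\begin{aligned}\frac{D_V}b={}&-d\,\phi(z_0)^2-m^2(\tau z_*-1)^2-2\nu\sum_j\frac{V_j}{z_0-y_j}\\&+g\Big((z_*^2-1)|G'(z_*)|-d\,|G'(z_0)|\Big)+\frac1b\sum_j\pi_j\frac{1-y_j^2}{(z_*-y_j)^2}.\end{aligned}$$

The second and third terms are nonpositive. The last term comes from the dependence of $z_*$ on $y$, and is at most $C/d$. By convexity, $|G'(z_*)|\le|G'(z_0)|$ and $(z_*-z_0)|G'(z_*)|\le\phi(z_0)$. Therefore
$$(z_*^2-1)|G'(z_*)|\le d\,|G'(z_0)|+C\phi(z_0)\le CM/d .$$
It follows that
$$d\,D_V\le-b\xi_1^2+CM,\qquad d\,V\cdot\nabla\xi_1\le2d^2|G'(z_0)|\le CM .$$

Apply (2.2) with $F=(\xi_1)_+^{2p-2}$. This is legitimate because $FV$, extended by zero, is $C^1$. We get
$$\mathbb E(\xi_1)_+^{2p}\le C\,\mathbb E\big[M(\xi_1)_+^{2p-2}\big]+Cp\,\mathbb E\big[M(\xi_1)_+^{2p-3}\big].$$
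With $x=\|(\xi_1)_+\|_{2p}$, Hölder's inequality gives $x^2\le C\|M\|_p(1+p/x)$. Hence either $x^2\le p$ or $x^2\le C\sqrt p\,\|M\|_p$. ∎

*Proof of Proposition 3.* For $k\le4$ and $a\le6$ we have $|X_k\xi_a|=|\sum_j(Qf_kT_a')(u_j)|\le CM_0$. By (2.3), Lemma 4(a) and $K\le S$, it follows that $|X_kD_k|\le CM^2$. Now (2.2) gives
$$\mathbb E|D_k|^p=-(p-1)\,\mathbb E\big[|D_k|^{p-2}X_kD_k\big]\le Cp\,\|D_k\|_p^{p-2}\|M\|_p^2 .$$
So $\|D_k\|_p\le C\sqrt p\,\|M\|_p$. With $K_p=K+\sqrt p$, (2.3) then gives $\|e_k\|_p\le CK_p\|M\|_p$. Lemmas 4 and 5 yield
$$\|R\|_p\,(S+\|R\|_p)\le C\|\mathcal E\|_p\le CK_p(S+\|R\|_p)+CK_p^2 .$$
Hence $\|R\|_p\le CK_p$. Markov's inequality gives $\mathbb P(R>eCK_p)\le e^{-p}$, and (3.1) follows. ∎

## 4. The free energy of the outer gas

**Proposition 6.** *Uniformly in $m$ and $\tau$,*
$$\log\frac{\mathcal Z(\tau)}{\mathcal Z(0)}=bgm\,\mathcal H(\tau)+\Phi+O(K^3/S),$$
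*where*
$$\Phi=\begin{cases}\frac14(\chi-2bg\nu)\log\varsigma-\frac b2\nu(2\nu-g)\log(1-\lambda^2)&\text{(bulk)},\\[2pt] \frac\chi4\log r-b\nu(2\nu-g)\log(1-\lambda^2)&\text{(soft)},\\[2pt] -\frac b2\nu(\nu-g)\log(1-\lambda^2)&\text{(hard)}.\end{cases}$$

*Proof.* **Step 1: moments.** For $k=1,2$, equation (2.3) involves only $\xi_1,\dots,\xi_4$. So $\mathbb ED_k=0$ and Proposition 3 give
$$\mathbb E\xi_k=\mu_k+O(K^2/S),\qquad k=1,2.\tag{4.1}$$
Next, $X_1\xi_1=\sum_jQ(u_j)(1-u_j^2)=S/2+O(R)$. The identity $\mathbb E[D_1\xi_1]=-\mathbb E[X_1\xi_1]$ therefore gives
$$\mathbb E\xi_1^2=\mu_1^2+\frac1{4b}+O(K^3/S).\tag{4.2}$$

**Step 2: a polynomial flow.** Let $h=A_1f_1+A_2f_2$, where
$$r^2(A_1,A_2)=(0,-\tfrac12)\ \text{(bulk)},\qquad(-2,-\tfrac\tau2)\ \text{(soft)},\qquad(-1,0)\ \text{(hard)}.$$
In each case, clearing denominators verifies that
$$(\partial_\tau+h\,\partial_u)\log(Q/Q_*)=-A_1\cos\theta-2A_2\cos2\theta.\tag{4.3}$$
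In the variable $\theta$, the field $h\,\partial_u$ has velocity $-A_1\sin\theta-A_2\sin2\theta$. So (4.3) is the continuity equation, and the flow of $h$ transports $\rho$ as $\tau$ varies. Consequently
$$(\partial_\tau+h\partial_u)U=\int h[u,v]\,\rho(dv),\qquad\frac d{d\tau}\int U\,d\rho=\iint h[u,v]\,d\rho\,d\rho,\qquad\mathcal H'=\int h'\,d\rho .$$

For $V_j=h(u_j)$ we have $\mathbb ED_V=0$, and hence
$$\partial_\tau\log\mathcal Z=\mathbb E[\partial_\tau\log\Omega+D_V]=b\,\mathbb E\Big[\iint h[u,v]\,d\xi\,d\xi+g\sum_jh'(u_j)+(\nu+g)(A_1\xi_1+2A_2\xi_2)\Big].$$
The double integral equals $-2A_2\xi_1^2$, and $h'=-2A_1\cos\theta-A_2(1+3\cos2\theta)$. Thus
$$\partial_\tau\log\mathcal Z=bgm\,\mathcal H'+b\,\mathbb E\big[-2A_2\xi_1^2+(\nu-g)A_1\xi_1+(2\nu-g)A_2\xi_2\big].\tag{4.4}$$

**Step 3: integration.** By (4.1) and (4.2), $r^2$ times the last term of (4.4) equals, up to $O(K^3/S)$,
$$\frac{2bg\nu-\chi}4+\frac b2\nu(2\nu-g)\lambda,\qquad-\frac{\chi\tau}4+b\nu(2\nu-g)\lambda,\qquad\frac b2\nu(\nu-g)\lambda$$
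in the bulk, soft and hard cases respectively. Since $S$ decreases with $\tau$, the assumption $S\ge K$ holds on all of $[0,\tau]$. Integrating with $d\tau/r^2=2\,d\lambda/(1-\lambda^2)$ gives $\Phi$. The errors add up to $O(K^3/S)$ because $\int_0^\tau d\tau'/(r^2Q_*)\le1/Q_*(\tau)$. ∎

## 5. The colony

Let $n\ge1$. The colonists will be described by one of two integrals.

**Interior outpost.** Let $J=(-1,1)$ with $a_j\in[-1,1]$, or $J=(-3,1)$ with $a_j\in[0,1]$. Put $w=\sum a_j^2$ and, for a real number $w_1$,
$$W(v)=w_1v-\sum_j\big(\log(1-a_jv)+a_jv\big),\qquad I_n=\int_{J^n}|\Delta(v)|^{2b}e^{-2b\sum W(v_i)}dv .$$
The model integral is Mehta's integral [F10]:
$$G_n(w)=\int_{\mathbb R^n}|\Delta(v)|^{2b}e^{-bw\sum v_i^2}dv=(2bw)^{-bn(n+g)/2}(2\pi)^{n/2}\prod_{j=1}^n\frac{\Gamma(1+jb)}{\Gamma(1+b)} .$$

**Hard outpost.** Let $a_j\in[0,1]$. Put $w=\sum a_j$, $w_1=0$ and
$$W(v)=-\sum_j\log(1-a_jv),\qquad I_n=\int_{(0,1)^n}|\Delta(v)|^{2b}\prod_i v_i^{b\alpha}e^{-2bW(v_i)}dv .$$
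The model integral is the Laguerre–Selberg integral [F10]:
$$G_n(w)=\int_{\mathbb R_+^n}|\Delta(v)|^{2b}\prod_i v_i^{b\alpha}e^{-2bwv_i}dv=(2bw)^{-bn(n+g+\alpha)}\prod_{j=1}^n\frac{\Gamma(1+jb)\,\Gamma(1+b\alpha+(j-1)b)}{\Gamma(1+b)} .$$

Under the probability laws defined by these two model integrals,
$$\mathbb E\max v_i^2\le Cn/w\quad\text{and}\quad\mathbb E\max v_i^2\le C(n/w)^2,\tag{5.1}$$
respectively. This follows from the tridiagonal and bidiagonal models of [DE], on bounding the norm of the matrix by three times its largest entry.

**Lemma 7.** *If $n+|w_1|\le cw$, then $\log\big(I_n/G_n(w)\big)=O\big(n(n+|w_1|)^2/w\big)$.*

*Proof.* *Hard outpost.* We have $W(v)\ge wv$, so $I_n\le G_n(w)$. For $v\le1/2$ we have $W(v)\le wv+wv^2$. Restrict the integral to $(0,1/2]^n$, which has model probability at least $1-C(n/w)^2$. Jensen's inequality and (5.1) give $I_n\ge G_n(w)e^{-Cn^3/w}$.

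*Interior outpost.* The function $W$ is convex on $J$, and
$$\frac{W(v)}w=\frac{w_1}w\,v+\frac{v^2}2+\sum_{k\ge3}c_kv^k,\qquad|c_k|\le1 .$$
Its minimum point $v_*$ therefore satisfies
$$v_*=O(|w_1|/w),\qquad W(v_*)=O(w_1^2/w),\qquad w_*:=W''(v_*)=w+O(|w_1|).$$

As in [BL], we pass to the coordinate in which the potential is exactly the model potential. Define an increasing map $v=\Psi(x)$ by
$$W(\Psi(x))=W(v_*)+w_*x^2/2 .$$
It is analytic and bounded in a fixed disc $|x|<2\delta$, with $\Psi'(0)=1$. For real $|x|\ge\delta$ in its domain, convexity gives $|W'(\Psi(x))|\ge cw$, and so $\Psi'(x)\le C|x|$. Hence, on the whole domain,
$$\log\Psi[x,x']\le\tfrac12\Psi''(0)(x+x')+C(x^2+x'^2).$$
On $[-\delta,\delta]^2$ the reverse inequality holds with $-C$ in place of $C$.

The substitution $v_i=\Psi(x_i)$ produces the factor $\prod_{i<j}\Psi[x_i,x_j]^{2b}\prod_i\Psi'(x_i)$. For some $\vartheta=O(n)$, this factor is at most $\exp(\vartheta\sum x_i+Cn\sum x_i^2)$. On $[-\delta,\delta]^n$ it is at least $\exp(\vartheta\sum x_i-Cn\sum x_i^2)$.

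For the upper bound, extend the integral to $\mathbb R^n$ and complete the square, using the translation invariance of $\Delta$. For the lower bound, restrict to $[-\delta,\delta]^n$, drop the linear term by the symmetry $x\mapsto-x$, and use (5.1). This gives
$$(1-Cn/w)\,G_n(w_*+Cn)\le e^{2bnW(v_*)}I_n\le e^{Cn^3/w}\,G_n(w_*-Cn).$$
Since $G_n(w)$ is a constant times $w^{-bn(n+g)/2}$, the lemma follows. ∎

Now let the $a_j$ and $w_1$ be functions of the outer gas.

**Proposition 8.** *Suppose that $K\le Cn$ and $|w_1|+|w-w_0|\le CR$, where $w_0\asymp S$ is deterministic. If $n\le c_0S$ with $c_0$ small enough, then*
$$\mathbb EI_n=G_n(w_0)\exp O(n^3/S).$$

*Proof.* Fix a small $\epsilon>0$, and then take $c_0$ small in terms of $\epsilon$. By (3.1), $\mathbb P(R>\epsilon S)\le Ce^{-c\epsilon^2S^2}$. On $\{R\le\epsilon S\}$, Lemma 7 gives
$$\log\big(I_n/G_n(w_0)\big)=O\big(n(n+R)^2/S\big).$$
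The lower bound follows from Jensen's inequality conditioned on this event.

By (3.1) and Jensen's inequality, $\mathbb E\exp(x(R-CK)_+^2)\le e^{Cx}$ for $0\le x\le c$. Taking $x=Cn/S$ bounds the contribution of $\{R\le\epsilon S\}$ by $G_n(w_0)e^{Cn^3/S}$.

On $\{R>\epsilon S\}$ we use $W\ge-3|w_1|$, which gives $I_n\le C^{n^2}e^{CnR}$. Stirling's formula gives $G_n(w_0)\ge(cn/S)^{Cn^2}$. So by (3.1) this event contributes at most $G_n(w_0)e^{-c\epsilon^2S^2}$ when $c_0$ is small. ∎

## 6. Proofs of the theorems

Fix $n$ and the interval, put $N=m+n$, and let $m\to\infty$. We write $\doteq$ for equality up to $O((n+1)^3/S)+o(1)$. The first error is uniform in $m$, and the second vanishes as $m\to\infty$. For $n=0$ set $I_0=G_0=1$.

The finite-$N$ probabilities converge for all $L,t,s$ outside a countable set. It suffices to treat those values, because the $P_n$ are left-continuous in $L,t,s$.

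### 6.1 Normalizing constants

We use two standard properties of $\Lambda$ [Sp]. The first is $\Lambda(x)-\Lambda(x+b)=\log(\Gamma(x)/\sqrt{2\pi})$. The second is that, for fixed $y$ and $\delta_y=2y-1-b$,
$$\Lambda(bm+y)=-\Big(\frac{bm^2+\delta_ym}2+\frac{y(y-1-b)}{2b}+\frac\chi{12}+\frac12\Big)\log(bm)+\frac{3bm^2}4+\frac{\delta_ym}2+o(1).$$

The normalizing constants of the three ensembles of §1 are [F10]
$$\mathcal C_N=\frac{(2\pi)^N\Gamma(1+bN)}{\Gamma(1+b)^N},\qquad\mathcal L_N=b^{-bN(N+g)}\prod_{j=0}^{N-1}\frac{\Gamma(1+jb)\Gamma(1+b+jb)}{\Gamma(1+b)},$$
$$\mathcal J_N(\alpha)=\prod_{j=0}^{N-1}\frac{\Gamma(1+b\alpha+jb)\,\Gamma(1+jb)\,\Gamma(1+b+jb)}{\Gamma(2+b\alpha+(N+j-1)b)\,\Gamma(1+b)} .$$
The products telescope in terms of $\Lambda$. With $k_0=3\Lambda(1)-(\frac{13\chi}{12}+1)\log2$, we obtain, up to $o(1)$,
$$\log\frac{\mathcal J_N(0)}{\mathcal C_N}=-(2bN^2+3bgN)\log2+\frac\chi4\log(bN)+k_0,\tag{6.1}$$
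$$\log\frac{\mathcal L_N}{\mathcal C_N}=bN(N+g)\log N-\frac{3bN^2}2-bgN+\frac\chi6\log(bN)+2\Lambda(1),\tag{6.2}$$
$$\log\frac{\mathcal J_N(\alpha)}{\mathcal J_N(0)}=\frac{b\alpha(\alpha+g)}2\log(bN)-\Big(2b\alpha N+\frac{b\alpha(\alpha+3g)}2\Big)\log2+\Lambda(1+b\alpha)-\Lambda(1).\tag{6.3}$$

At $\tau=0$ we have $Q=1$ and $U=-\log2$. So in all three cases $\mathcal Z(0)=2^{2bm^2+bgm}\mathcal J_m(0)$. Proposition 6 and (6.1) then give, whenever $K\le C(n+1)$,
$$\log\frac{\mathcal Z(\tau)}{\mathcal C_m}\doteq bgm(\mathcal H-2\log2)+\frac\chi4\log(bm)+k_0+\Phi.\tag{6.4}$$

Finally let $\Pi=\binom Nn\mathcal C_m/\mathcal C_N$. Then $\Pi\sim m^{bgn}b^{-bn}(\Gamma(1+b)/2\pi)^n/n!$, and so
$$\Pi\,G_n(w_0)\sim(bm)^{bgn}H_n\times\begin{cases}(2bw_0)^{-bn(n+g)/2}&\text{(interior)},\\ (2bw_0)^{-bn(n+g+\alpha)}e^{\Lambda(1+b\alpha)-\Lambda(1+b\alpha+bn)}&\text{(hard)}.\end{cases}\tag{6.5}$$

### 6.2 The bulk

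The gap is the arc $|\varphi|<\pi L/N$. Let $\varepsilon=\tan(\pi L/2N)$ and choose $\tau$ so that $\varsigma=\sin(\pi L/2N)$. Then $2\varepsilon=(1-\lambda)/\sqrt\lambda$, $Q=2\tau(u^2+\varepsilon^2)$ and $mQ_*\to\pi L$.

Here $\rho$ is a Poisson kernel in the variable $2\theta$, which gives
$$e^{2U}=\lambda(u^2+\varepsilon^2),\qquad\int U\,d\rho=\log\frac{1-\lambda^2}2,\qquad\mathcal H=\log(1-\lambda^2)+\log(1+\lambda).$$

Let $Y$ be the integral of $|\Delta(e^{i\varphi})|^{2b}\prod_j|1-e^{i\varphi_j}|^{2bn}$ over $m$ points outside the gap. The substitution $u_j=\varepsilon\cot(\varphi_j/2)$ turns it into the outer gas with $\nu=n$:
$$\begin{aligned}Y&=(2\varepsilon)^{bm(m+g+2n)}\int_{[-1,1]^m}|\Delta(u)|^{2b}\prod_j(u_j^2+\varepsilon^2)^{-b(m+n+g)}du\\&=(2\varepsilon)^{bm(m+g+2n)}\,\lambda^{bm(m+n+g)}\Big(\frac{1-\lambda^2}2\Big)^{-bm(m+2n+2g)}\mathcal Z(\tau).\end{aligned}$$
By (6.4),
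$$\log\frac Y{\mathcal C_m}\doteq\frac{bm^2}2\log(1-\varsigma^2)+2bmn\log(1+\varsigma)+\frac{bgm}2\log\lambda+\frac\chi4\log(bm)+k_0+\Phi .$$

For a point $\varphi$ in the gap put $v=\tan(\varphi/2)/\varepsilon\in(-1,1)$. Then
$$|e^{i\varphi}-e^{i\varphi_j}|=|1-e^{i\varphi_j}|\,(1-vu_j)\cos(\varphi/2),\qquad\cos(\varphi/2)=1+O(m^{-2}).$$
So the probability of exactly $n$ points in the gap is
$$(1+o(1))\,\frac Y{\mathcal C_m}\,(2\varepsilon)^{bn(n+g)}\,\Pi\,\mathbb EI_n,$$
with $J=(-1,1)$, $a_j=u_j$, $w_1=\xi_1$ and $w=m(1-\lambda)/2+\xi_2/2$.

Proposition 8 applies with $w_0=m(1-\lambda)/2\to S/2$. Now insert (6.5) and
$$\varsigma\sim\frac S{2m},\qquad2\varepsilon\sim\frac Sm,\qquad\log\lambda\sim-\frac Sm,\qquad1-\lambda^2\sim\frac{2S}m .$$
All powers of $m$ cancel, and we obtain (1.1).

### 6.3 The soft edge

Choose $\tau$ so that $4m\tau=4N-2^{4/3}N^{1/3}t$. Then $mr^3\to\sqrt2\,t^{3/2}$. Write $x=2m\tau(1+y)$, so that the gap is $\{y>1\}$.

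For a point in the gap put $y=z_0-(z_0-1)v$, where $z_0=1/\tau$. Its limiting Airy coordinate is $-t(1+v)/2$. We first compute the probability $\tilde P_n$ that there are exactly $n$ points in $(-t,\infty)$ and none in $[t,\infty)$. This corresponds to $J=(-3,1)$.

Let $Y$ be the integral of (2.1) with $\nu=n$. At finite $N$, the probability of exactly $n$ points in the gap, all with $v\in J$, is
$$\tilde P_{n,N}=\frac{\mathcal C_N}{\mathcal L_N}(2m\tau)^{bN(N+g)}e^{-2bNm\tau}\,\frac Y{\mathcal C_m}\,(e\tau)^{-2bmn}(z_0-1)^{bn(n+g)}\,\Pi\,\mathbb EI_n .$$
Here
$$W(v)=-m(1-\tau)v-\sum_j\log(1-a_jv),\qquad a_j=\frac{z_0-1}{z_0-y_j}=\frac{1+\tau u_j}{1+\tau}.$$
Thus $w_1=\tau\xi_1/(1+\tau)$ and $w=M_0/(1+\tau)^2$. Proposition 8 applies with $w_0=mr^3/(1+\tau)^2\to S/4$.

By (2.1), (6.2) and (6.4),
$$\begin{aligned}\log\frac{\tilde P_{n,N}}{\Pi\,G_n(w_0)}\doteq{}&bm^2\Big(\log\tau-2\tau+\frac{\tau^2}2+\frac32\Big)+bm(2n-g)(\psi-\tau+\log2)+bgm(\log\tau+1-\tau)\\&+\frac\chi{12}\log(bm)+k_0-2\Lambda(1)+\Phi+bn(n+g)\log\big(2(z_0-1)\big).\end{aligned}$$
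Now $r\asymp m^{-1/3}$, and
$$\log\tau-2\tau+\frac{\tau^2}2+\frac32=-\frac{r^6}{24}+O(r^8),\qquad\psi-\tau+\log2=\frac{r^3}3+O(r^4),\qquad\log\tau+1-\tau=O(r^4).$$
Also $2(z_0-1)\sim r^2$ and $1-\lambda^2\sim2r$. Together with (6.5), this proves (1.2) with $\tilde P_n$ in place of $P_n^{\rm soft}$.

It remains to remove the cutoff at $t$. The density $f$ of the ordered Laguerre points is a product of one-variable factors and factors $(x_i-x_j)_+^\beta$. It therefore satisfies $f(x\vee x')f(x\wedge x')\ge f(x)f(x')$. For such a density, an increasing event and a decreasing event are negatively correlated, by the FKG inequality [KR]. Passing to the limit,
$$\sum_{k\le n}(P_k^{\rm soft}-\tilde P_k)=\mathbb P(\zeta_{n+1}\le-t,\ \zeta_1\ge t)\le\mathbb P(\zeta_1\ge t)\sum_{k\le n}P_k^{\rm soft}.$$
By [RRV, Theorem 1.3], $\mathbb P(\zeta_1\ge t)\le e^{-ct^{3/2}}$ for large $t$. Hence
$$0\le P_n^{\rm soft}-\tilde P_n\le2e^{-cS}\sum_{k\le n}\tilde P_k.\tag{6.6}$$

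Let $\mathcal M_k$ be the right side of (1.2) with $k$ in place of $n$. For $k+1\le c_0S$ with $c_0$ small, Stirling's formula gives
$$\frac{\mathcal M_{k+1}}{\mathcal M_k}=e^{2bS/3}(8bS)^{\frac12-b(k+1)}\frac{\Gamma(b(k+1))}{\sqrt{2\pi}}\ge1 .$$
So the right side of (6.6) is at most $2(n+1)e^{-cS}\mathcal M_n\,e^{C(n+1)^3/S}$. This proves (1.2).

### 6.4 The hard edge

The gap is $(0,\delta)$ with $\delta=s/(4N^2)$. Choose $\tau$ so that $\varsigma^2=(1-\tau)/(1+\tau)=\delta$. Then $mQ_*\to\sqrt s$. Here $\rho$ is a Poisson kernel in $\theta$, and
$$e^U=\lambda Q/\tau,\qquad\int U\,d\rho=\log\frac{(1-\lambda^2)^2}2,\qquad\mathcal H=2\log(1-\lambda^2).$$

Put $\alpha'=\alpha+2n$. The substitution $x_j=(1-\tau)/Q(u_j)$ gives the outer gas with $\nu=\alpha'+g$:
$$\begin{aligned}Y&:=\int_{[\delta,1]^m}|\Delta(x)|^{2b}\prod_jx_j^{b\alpha'}dx\\&=\Big(\frac{(1-\lambda)^2}{2\lambda}\Big)^{bm(m+g+\alpha')}\lambda^{bm(2m+2g+\alpha')}\Big(\frac{(1-\lambda^2)^2}2\Big)^{-bm(m+2g+\alpha')}\mathcal Z(\tau).\end{aligned}$$

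Write the points in the gap as $\delta v_i$. The probability of exactly $n$ such points is
$$P_{n,N}=\frac{\mathcal C_N}{\mathcal J_N(\alpha)}\,\frac Y{\mathcal C_m}\,\delta^{bn(n+g+\alpha)}\,\Pi\,\mathbb EI_n,$$
with a hard outpost, $a_j=\delta/x_j$ and $w=M_0/(1+\tau)$. Proposition 8 applies with $w_0=mr/(1+\tau)\to S/2$.

By (6.1), (6.3) and (6.4),
$$\begin{aligned}\log\frac{P_{n,N}}{\Pi\,G_n(w_0)}\doteq{}&bm(m+g)\log(1-\varsigma^2)+2bm\alpha'\log(1+\varsigma)+2bn(n+g+\alpha)\log\varsigma+\Phi\\&-\frac{b\alpha(\alpha+g)}2\log(bm)+\frac{b\alpha'(\alpha'+3g)}2\log2+\Lambda(1)-\Lambda(1+b\alpha).\end{aligned}$$
Inserting (6.5), $\varsigma\sim S/(2m)$ and $1-\lambda^2\sim2S/m$ gives (1.3). This completes the proof of Theorem 1. ∎

### 6.5 Proof of Theorem 2

Fix $n$. Let $S\to\infty$, and let $m\to\infty$ fast enough that the finite-$N$ conditional laws approximate the limiting ones. The conditional density of the colonists is the expectation of the integrand of $I_n$, divided by $\mathbb EI_n$. In the bulk this holds up to a factor $1+o(1)$. At the soft edge it holds after discarding an event whose conditional probability tends to zero, by (6.6).

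By Proposition 3, $R$ is bounded in probability. So for each fixed $x$ we have, in probability, $W(x/\sqrt{w_0})\to x^2/2$ at an interior outpost and $W(x/(2w_0))\to x/2$ at a hard outpost. By Proposition 8, $\mathbb EI_n/G_n(w_0)\to1$.

Fatou's lemma now shows that the lower limit of the rescaled conditional density is pointwise at least the model density. Both have total mass one, so the densities converge in $L^1$. The limiting values $w_0=S/2$, $S/4$ and $S/2$ in the three cases give the stated scalings. ∎
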